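\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amsmath,amssymb,mathtools,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ex}{\mathrm e}
\newcommand{\jz}{\langle z\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\X}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bt}{\mathbf t}
\newcommand{\bx}{\mathbf x}
\newcommand{\sh}{\mathsf h}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
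\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Positive solutions in a half-space]{Positive solutions of the Lane-Emden equation\\ in a half-space in every dimension $n\ge4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
It has been conjectured that $-\Delta u=u^p$ has no positive solution in a half-space with zero Dirichlet data, for any $p>1$. This is known for solutions that are monotone, bounded on finite strips, or stable outside a compact set. We prove that the conjecture is false in dimension four, and hence in every dimension $n\ge4$: positive classical solutions exist for all $p$ in an interval $(p_0,5)$. They even approximate a large class of supersolutions.

The solutions are limits of supersolutions whose defects are moved to infinity. At each stage, a part of the defect is replaced by many thin periodic solutions concentrated along lines. These are held in place by new sources lying farther away.
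\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Background}
We consider classical solutions $u\in C^2(\R^n_+)\cap C(\overline{\R^n_+})$ of
\begin{equation}\label{eq:LE}
 \begin{cases}
 -\Delta u=u^p&\text{in }\R^n_+=\{x_n>0\},\\
 u=0&\text{on }\partial\R^n_+,
 \end{cases}
\end{equation}
where $p>1$. Gidas and Spruck \cite{GS} met this problem in their work on a priori bounds. They proved that it has no positive solution if $p\le(n+2)/(n-2)_+$. For larger $p$, bounded solutions were excluded in increasing ranges of exponents by Dancer \cite{D92} and Farina \cite{F}, and for all $p$ by Chen, Lin and Zou \cite{CLZ}.

Later work weakened the boundedness assumption. Dupaigne, Sirakov and Souplet \cite{DSS} excluded solutions that are monotone in $x_n$, and therefore those bounded on finite strips. Sciunzi and Vuono \cite{SV} require only directional boundedness on strips. Dupaigne, Farina and Petitt \cite{DFP} excluded solutions that are stable outside a compact set. For the system
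\begin{equation}\label{eq:sys}
 -\Delta u=v^p,\quad-\Delta v=u^q\quad\text{in }\R^n_+,\qquad u=v=0\quad\text{on }\partial\R^n_+,
\end{equation}
Li and Souplet treated solutions bounded on finite strips \cite{LS1} and then monotone solutions \cite{LS2}. Cheng, Huang and Zou \cite{CHZ} treated solutions stable outside a compact set.

These theorems support the conjecture, stated for instance in \cite{DFP}, that \eqref{eq:LE} never has a positive solution. By \cite{DSS}, the conjecture is equivalent to the monotonicity of all nonnegative solutions, a question recorded in \cite{LS2} as open for $n\ge3$.

\subsection{Main results}
We show that the conjecture fails already in dimension four.

\begin{theorem}\label{thm:main}
There exists $p_0\in(3,5)$ such that, for every $p\in(p_0,5)$ and every $n\ge4$, problem \eqref{eq:LE} has a positive classical solution.
\end{theorem}

Theorem~\ref{thm:main} follows from an approximation theorem. For $x\in\R^4_+$ we write $y=(x_3,x_4)\in\R^2_+$ and
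\[
 \phi(x)=x_4(1+|y|^2)^{-7/8}.
\]

\begin{theorem}\label{thm:approx}
Let $n=4$ and $p\in(p_0,5)$. Let $u_0=u_0(y)$ be smooth in $\R^2_+$, with $0<u_0\le C\phi$. Assume that $\nu_0:=-\Delta u_0-u_0^p$ is nonnegative, and that its support is an unbounded subset of $\{x_4\ge1\}$. Then, for every $\eps>0$, problem \eqref{eq:LE} has a positive classical solution $u$ such that
\[
 u\ge u_0-\eps\phi,\qquad \sup_{x\in\R^4_+}\int_{B_1(x)\cap\R^4_+}|u-u_0|\le\eps.
\]
\end{theorem}

\begin{remark}
By \cite{DSS,DFP}, our solutions are not monotone in $x_n$, are unbounded on some finite strip, and are unstable outside every compact set. The pair $(u,u)$ solves \eqref{eq:sys} with $q=p$. Thus, when $n\ge4$, the monotonicity hypothesis cannot be removed from either of the two main theorems of \cite{LS2}. The number $p_0$ is not explicit. We make no claim about $n=3$ or about the other supercritical exponents.
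\end{remark}

\subsection{Plan of the proofs}
For $p$ slightly below $5$, we construct a positive solution $W$ in $\R^4$ which is periodic in $x_1$ and decays like the inverse distance to the $x_1$-axis (Proposition~\ref{prop:string}). We call it a \emph{string}. Put $\alpha=2/(p-1)$. If $W$ is rescaled to have period $\ell$, then the mass of $W^p$ per unit length is of order $\ell^{1-\alpha}$. Its tension, which is the flux of the stress tensor, is of order $\ell^{1-2\alpha}$. Since $1/2<\alpha<1$, thin strings are both light and stiff.

Suppose that the defect $-\Delta u-u^p$ of a supersolution contains a term that is constant in a direction parallel to the boundary. We replace this term by about $\ell^{\alpha-1}$ parallel strings (Proposition~\ref{prop:step}). The surrounding field exerts a force on each string, and it may excite an oscillating Jacobi field. We cancel both effects by adding nonnegative sources along lines that cross the string far from the origin (Proposition~\ref{prop:inner}). The new sources are again constant in directions parallel to the boundary, so the procedure can be repeated. In the limit no defect is left.

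Several ingredients have known antecedents. The bifurcation of $W$ from a cylinder follows Dancer's construction \cite{D01} for $\Delta u-u+u^p=0$. Periodic solutions of that equation are used as building blocks in \cite{M,DKPW}. Balancing by fluxes is familiar from constant mean curvature surfaces \cite{KKS}. Bubbling along curves near the exponent $(n+1)/(n-3)$, and the resonance that accompanies it, appear in \cite{DMP}. The passage from many thin objects to a diffuse term is in the spirit of \cite{CM}, and the final iteration resembles the moving of poles in Runge's theorem.

Section~\ref{sec:string} studies $W$. Section~\ref{sec:red} reduces the equation for a bent string to a scalar difference equation, which is treated in Section~\ref{sec:inner}. The theorems are proved in Section~\ref{sec:proof}.

\section{The periodic string and its Jacobi fields}\label{sec:string}

From now on $n=4$ and $4.95<p<5$, so that $1/2<\alpha<0.51$. We write $x=(s,z)\in\R\times\R^3$, $r=|z|$, $\jz=(1+r^2)^{1/2}$ and $Q_m=[m-\frac12,m+\frac12)\times\R^3$. Let $\X_j$ be the space of functions $g$ with $\jz^jg\in L^\infty$, and let $G(x)=(4\pi^2|x|^2)^{-1}$. Integrating first in $s'$, we find
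\begin{equation}\label{eq:conv}
 \int_{\R^4}|x-x'|^{-2-i}\langle z'\rangle^{-13/4}\dd x'\le C\jz^{-1-i},\qquad i=0,1.
\end{equation}
A function $\psi$ has \emph{quasi-momentum} $k$ if $\psi(x+e_1)=\ex^{ik}\psi(x)$. Given $W$, we put $P=pW^{p-1}$. A \emph{Jacobi field} is a complex solution $\psi\in\X_1$ of $-\Delta\psi=P\psi$.

\begin{proposition}\label{prop:string}
There is $p_0\in(4.95,5)$ such that, for $p\in(p_0,5)$, the equation $-\Delta W=W^p$ has a solution in $\R^4$ which is even and $1$-periodic in $s$, radial in $z$, and has the following properties.
\begin{itemize}
\item[(i)] We have $W=G*W^p$, $C^{-1}\le\jz W\le C$, $\nabla W\in\X_2$, and
\[
 \tau:=\int_{Q_0}\Big(\frac12|\nabla_zW|^2-\frac12W_s^2-\frac{W^{p+1}}{p+1}\Big)\dd x>0.
\]
\item[(ii)] There are lines $\Gamma_1,\dots,\Gamma_4$, each parallel to $e_2$ or to $e_1+e_2$, such that the vectors $\int_{\Gamma_j}\nabla W$ form a basis of $\R^4$.
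\item[(iii)] The Jacobi fields of quasi-momentum $0$ are spanned by $\partial_1W,\dots,\partial_4W$.
\item[(iv)] At most one $k_*\in(0,\pi]$ is the quasi-momentum of a Jacobi field $\psi\ne0$. If $k_*$ exists, then $k_*<\pi$, the field $\psi$ is radial in $z$ and unique up to a factor, $\psi,\nabla\psi\in\X_4$, and $\operatorname{Im}\int_{Q_0}\bar\psi\psi_s\ne0$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $U=3^{1/4}\jz^{-1}$, so that $-\Delta U=U^5$ in $\R^3$, and put $Z_0=\frac12U+z\cdot\nabla U$. The first two eigenvalues of $-\Delta v=\mu U^4v$ in $\dot H^1(\R^3)$ are $1$, which is simple, and $5$, with eigenspace spanned by $Z_0$ and the partial derivatives of $U$; see \cite{BE}. Hence $-\Delta-5U^4$ has exactly one negative eigenvalue $-\lambda_0$. Its eigenfunction $Z_1>0$ is radial and decays exponentially. We take $\int Z_1^2=1$. With $U_\mu=\mu^{1/2}U(\mu\,\cdot)$, differentiation of $\int U_\mu^6\log U_\mu$ and $\int U_\mu^5$ at $\mu=1$ gives
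\begin{equation}\label{eq:Z0}
 \int Z_0U^5\log U=\frac1{12}\int U^6=:I_0,\qquad \int5U^4Z_0=-\frac12\int U^5\ne0.
\end{equation}
We solve
\begin{equation}\label{eq:Wlam}
 -\Delta_zW-\lambda W_{tt}=W^p,\qquad t\in\R/2\pi\Z.
\end{equation}
Setting $t=\sqrt\lambda\,s$ and rescaling then gives period $1$. In this proof $(f,g)=\frac1{2\pi}\int_0^{2\pi}\int_{\R^3}fg$ is bilinear, $v^0$ is the mean of $v$ in $t$, and $v^\perp=v-v^0$.

For $0\le k\le\frac12$, the operator $G_{\lambda,k}=(-\Delta_z-\lambda(\partial_t+ik)^2)^{-1}$ acts on the $j$th Fourier mode by convolution with $\ex^{-\sqrt\lambda|j+k|r}/(4\pi r)$. It maps $\X_4$ to $\X_1$ by \eqref{eq:conv}. On functions of mean zero it is bounded in $\X_2$, and from $L^2$ to $H^2$. These bounds are uniform in $k$ and in $\lambda$ near $\lambda_0$. For fixed $k>0$ it is also bounded in $\X_4$, which gives the decay in (iv).

\smallskip
\textbf{Step 1.} \textit{Bifurcation.}
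Consider $\mathcal M(W,\lambda,p)=W-G_{\lambda,0}W^p$ on the functions in $\X_1$ that are even in $t$ and radial in $z$. This map is smooth near $(U,\lambda_0,5)$. At that point, $\partial_W\mathcal M$ is a compact perturbation of the identity. Its kernel is spanned by $Z_0$ and $Z_1\cos t$, and its range is the annihilator of $5U^4Z_0$ and $5U^4Z_1\cos t$.

Write $W=U+\eps Z_1\cos t+R$, with $R$ in this range. The Lyapunov--Schmidt reduction determines $R(\eps,\lambda,p)$ and leaves the equations
\[
 B_0:=(5U^4Z_0,\mathcal M)=0,\qquad \eps B_1:=(5U^4Z_1\cos t,\mathcal M)=0.
\]
The symmetry $t\mapsto t+\pi$ shows that $B_0$ and $B_1$ are smooth and even in $\eps$. At $(0,\lambda_0,5)$ both vanish, and
\[
 \partial_\lambda B_0=0,\qquad\partial_pB_0=-I_0,\qquad\partial_\lambda B_1=\tfrac12.
\]
The implicit function theorem gives smooth even functions $\lambda(\eps)$, $p(\eps)$ and solutions $W=U+\eps Z_1\cos t+O(\eps^2)$ of \eqref{eq:Wlam}. The expansion holds in $\X_1$ and, by \eqref{eq:conv}, for the gradients in $\X_2$. Testing \eqref{eq:Wlam} with $W$ and with $z\cdot\nabla_zW$, we get $\lambda(W_t,W_t)=\frac{5-p}{2(p+1)}(W^p,W)$. Therefore
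\begin{equation}\label{eq:pprime}
 I_0\,p'(\eps)=-\lambda_0\eps+o(\eps).
\end{equation}
So the small $\eps>0$ cover an interval $(p_0,5)$. Property (i) holds for small $\eps$, since $\int(\frac12|\nabla U|^2-\frac16U^6)>0$. The convergence of the gradients in $\X_2$, together with local $C^2$ convergence, also gives $W_r<0$ for $r>0$.

\smallskip
\textbf{Step 2.} \textit{Proof of (ii).}
The lines $e_3+\R e_2$ and $e_4+\R e_2$ give nonzero multiples of $e_3$ and $e_4$. The function $\xi:=-W_t/\eps$ tends to $Z_1\sin t$ in $\X_2$. Now $Z_1(z)\sin(\sqrt{\lambda_0}s)$ has nonzero integral on some line parallel to $e_2$. The same is true for some line parallel to $e_1+e_2$. Otherwise the radial function $\widehat{Z_1}$ would vanish on a plane, hence outside a ball, although it is real analytic. For small $\eps$, the integral of $W_s$ is thus nonzero on both lines. The integral of $\partial_2W$ is zero on the first line and equals $-\int W_s$ on the second. This proves (ii).

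\smallskip
\textbf{Step 3.} \textit{Nonradial Jacobi fields.}
Let $\psi$ be a Jacobi field with real quasi-momentum and with zero means on the spheres $|z|=r$. Then $\int_{Q_0}(|\nabla\psi|^2-P|\psi|^2)=0$. The positive function $h=-W_r$ solves $-\Delta h+2r^{-2}h=Ph$. We test this equation with $|\psi|^2/h$, after cutting $\psi$ off near $r=0$ and $r=\infty$. Fatou's lemma gives
\[
 \int_{Q_0}h^2|\nabla_{s,r}(\psi/h)|^2\le\int_{Q_0}\big(|\nabla_{s,r}\psi|^2+2r^{-2}|\psi|^2-P|\psi|^2\big)\le0.
\]
The last inequality is Poincar\'e's inequality on $S^2$. Thus $\psi/h$ is a fixed spherical harmonic of degree one, and $\psi$ is a combination of $\partial_2W,\partial_3W,\partial_4W$. It remains to study radial fields.

\smallskip
\textbf{Step 4.} \textit{Radial Jacobi fields as $\eps\to0$.}
We write such a field as $\ex^{ikt}v$, where $0\le k\le\frac12$ and $v$ is periodic. With $\cL=-\Delta_z-\lambda\partial_t^2-P$, its equation is $\cL v=\lambda(2ikv_t-k^2v)$. Put $\Theta=\alpha W+z\cdot\nabla_zW$ and $\Upsilon=\partial_\eps W$. Then
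\[
 \cL\xi=0,\qquad\cL\Theta=-2\lambda\eps\xi_t,\qquad\cL\Upsilon=-\lambda'\eps\xi_t+p'W^p\log W.
\]
The functions $\xi,\Theta,\Upsilon$ converge in $\X_1$ to $Z_1\sin t$, $Z_0$, $Z_1\cos t$. By these equations, $\xi_t$ converges in $\X_2$, and $\xi,\Theta^\perp,\Upsilon^\perp$ converge in $H^2$. Green's formula gives
\begin{equation}\label{eq:green}
 (v,\cL h)+\lambda(v,2ikh_t+k^2h)=0,\qquad h\in\{\xi,\Theta,\Upsilon\}.
\end{equation}
Taking $h=\xi$ if $k>0$, and $h=\Theta$ if $k=0$, we obtain
\begin{equation}\label{eq:ward}
 2i(v,\xi_t)+k(v,\xi)=0.
\end{equation}

Consider any sequence $\eps\to0^+$ with fields $v\notin\C\xi$. We pass to subsequences freely. Write $v=\beta\xi+\tilde v$ with $(\tilde v,Z_1\sin t)=0$, and normalize by $\|\tilde v\|_\infty+|\beta|k=1$. Since
\[
 \tilde v=G_{\lambda,k}\big(P\tilde v+\lambda\beta k(2i\xi_t-k\xi)\big),
\]
we may assume that $\tilde v$ converges uniformly to some $\tilde v_\infty\in\X_1$, and that $\tilde v^\perp$ converges in $H^2$. We have $k\to0$. Indeed, if the limit $k$ were positive, then $v$ would have a nonzero limit, and one of its Fourier modes would be an eigenfunction of $-\Delta-5U^4$ with eigenvalue $-\lambda_0(j+k)^2\ne-\lambda_0$. Testing the limiting equation with $Z_1\cos t$ next gives $\beta k\to0$. Hence $\tilde v_\infty$ is a nonzero combination of $Z_0$ and $Z_1\cos t$, and \eqref{eq:ward} removes the second term. After a new normalization,
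\[
 \tilde v\to Z_0\ \text{uniformly},\qquad\tilde v^\perp\to0\ \text{in }H^2.
\]
Parity in $t$, \eqref{eq:Z0} and \eqref{eq:pprime} now give
\begin{equation}\label{eq:ups}
 (v,\cL\Upsilon)=(\tilde v,\cL\Upsilon)=-\lambda_0\eps+o(\eps).
\end{equation}
If $k=0$, this contradicts \eqref{eq:green}. This proves (iii).

\smallskip
\textbf{Step 5.} \textit{Proof of (iv).}
The convolution of $\ex^{-a_1r}/(4\pi r)$ and $\ex^{-a_2r}/(4\pi r)$ in $\R^3$ is
\[
 \frac1{4\pi(a_1+a_2)}\cdot\frac{\ex^{-a_1r}-\ex^{-a_2r}}{(a_2-a_1)r}.
\]
The second factor lies in $(0,1]$ and tends to $1$ as $a_1,a_2\to0$. Consequently, if $f_j\to f_j^\infty$ in $L^1(\R^3)$ and $0<k_1+k_2\to0$, then
\begin{equation}\label{eq:tail}
 (k_1+k_2)(G_{\lambda,k_1}f_1,G_{\lambda,k_2}f_2)\to\frac1{4\pi\sqrt{\lambda_0}}\int f_1^\infty\int f_2^\infty.
\end{equation}
Let $c_0>0$ be this limit when $f_1^\infty=f_2^\infty=5U^4Z_0$.

Return to the sequence of Step 4, now with $k>0$. By \eqref{eq:tail}, $k(v,\Theta)\to c_0$ and $k(v,\Upsilon)=O(1)$. Formula \eqref{eq:green} with $h=\Theta$ and \eqref{eq:ward} give $k(v,\Theta)=i(v,\eps\xi-2\Theta_t)$. Since $\Theta_t=-\eps(\alpha\xi+z\cdot\nabla_z\xi)$, the right-hand side equals $i\eps\beta(2\alpha-2)(\xi,\xi)+o(1)$. Hence $\eps\beta\to2ic_0$. Formula \eqref{eq:green} with $h=\Upsilon$ and \eqref{eq:ups} give $\eps(1+o(1))+ik\beta(1+o(1))=O(k)$. Thus
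\begin{equation}\label{eq:asy}
 \eps\beta\to2ic_0,\qquad k/\eps^2\to1/(2c_0).
\end{equation}
In particular, for small $\eps$ we have $k<\frac12$, and the linear map $v\mapsto\beta$ is injective for each $k>0$.

Finally, take two such fields $(k_1,v_1)$ and $(k_2,v_2)$, possibly equal, for the same $\eps$. Put $\mathcal D=-2i\partial_t+k_1+k_2$. Green's formula gives $(k_1-k_2)(\bar v_2,\mathcal Dv_1)=0$. By \eqref{eq:ward} and \eqref{eq:asy}, we have $(\xi,\mathcal D\tilde v_j)=-k_j\beta_j(\xi,\xi)+O(\eps^2)$. When we expand $(\bar v_2,\mathcal Dv_1)$, the three terms containing $\xi$ therefore cancel up to $O(\eps)$. By \eqref{eq:tail},
\[
 (\bar v_2,\mathcal Dv_1)=(\overline{\tilde v_2},\mathcal D\tilde v_1)+O(\eps)\to c_0\ne0.
\]
So $k_1=k_2$ for small $\eps$. The case $v_1=v_2$ gives the last assertion of (iv).
\end{proof}

We fix $p\in(p_0,5)$ and $W$. We present the argument in the case where $k_*$ exists. The other case only requires omitting some steps; see Remark~\ref{rem:nok}.

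\section{A reduction for bent strings}\label{sec:red}

\subsection{The augmented equation}
Let $N$ be a large integer. All constants in this section are independent of $N$. We identify a function on $\R^4$ with the sequence of its restrictions to the cells $Q_m$, translated to $Q_0$. For sequences we put $(Sh)_m=h_{m+1}$, $D=S-I$ and $D_2=S+S^{-1}-2I$. We also set
\[
 \gamma=\tfrac{19}{20},\qquad\kappa_j=(1+|j|)^{-1-\gamma},\qquad\text{so that }\kappa*\kappa\le C\kappa.
\]

The unknown is $\Xi=(g,Y,c)$, with $g\in\X_{13/4}$ and $Y,c\in\ell^\infty(\Z;\C^4)$. The datum is $d=(V,F)$, where $V\in L^\infty(\R^4)$ vanishes for $|z|>2N^{1/2}$ and $F\in\ell^\infty(\Z;\C^4)$. We write
\[
 |\Xi|_m=\max\{\|\jz^{13/4}g\|_{L^\infty(Q_m)},|Y_m|,|c_m|\},\qquad|d|_m=\max\{\|V\|_{L^\infty(Q_m)},|F_m|\}.
\]
The supremum over $m$ is denoted by $\|\cdot\|_\infty$, and $\|(\Xi,d)\|_*=\|\Xi\|_\infty+N^{1/2}\|d\|_\infty$.

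Fix $0\le\eta\in C_c^\infty(\frac14,\frac34)$, symmetric about $\frac12$, with integral one. Put $\eta_m=\eta(\cdot-m)$, and define a compactly supported $\varpi_m$ by $\varpi_m'=\eta_{m-1}-\eta_m$. The $\varpi_m$ form a partition of unity. The sequence $Y$ determines a deformation
\[
 \Phi(x)=x+X(s),\qquad X(0)=0,\quad X'=\sum_mY_m\eta_m,\qquad J=\det\nabla\Phi=1+X_1'.
\]
For small real $\Xi$, set $w=G*[(W^p+g)\circ\Phi^{-1}]$. A tilde denotes composition with $\Phi$, so that
\begin{equation}\label{eq:wtilde}
 \widetilde{\nabla^iw}(x)=\int(\nabla^iG)(\Phi(x)-\Phi(x'))\,(W^p+g)(x')J(s')\dd x',\qquad i=0,1.
\end{equation}
For small complex $\Xi$ we use \eqref{eq:wtilde} as a definition, with $G(x)=(4\pi^2x\cdot x)^{-1}$. The \emph{flux} is
\[
 \cF_m=\int\eta_m(s)\Big[\widetilde{\partial_1w}\,\widetilde{\nabla w}-\Big(\frac12\widetilde{\nabla w}\cdot\widetilde{\nabla w}-\frac{(\tilde w+V)^{p+1}}{p+1}\Big)e_1\Big]\dd x.
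\]
By unique continuation, the $\partial_jW$ are linearly independent on $B_{1/4}$. Choose an odd $Z\in C_c^\infty(B_{1/4};\R^4)$ with $\int Z\otimes\nabla W=I$, and put $Z^m=Z(\cdot-me_1)$. Define
\[
 \cN(\Xi,d)=\Big(W^p+g-(\tilde w+V)^p-\sum_mc_m\cdot Z^m,\ \Big(\int\frac{gZ^m}P\Big)_m,\ (\cF_m+\tau e_1-F_m)_m\Big).
\]
Its values are normed like $\Xi$.

The reflection $x\mapsto-x$ acts on functions by composition. It acts on $Y$, $F$ and the third component of $\cN$ by $h_m\mapsto h_{-m-1}$. It acts on $c$ and the second component of $\cN$ by $h_m\mapsto-h_{-m}$, and on scalar sequences by $a_m\mapsto a_{-m}$.

\begin{definition}
A map $\mathcal M$ of $(\Xi,d)$ is \emph{regular} if it is holomorphic on a ball $\|(\Xi,d)\|_*<\eps_0$, vanishes at $0$, commutes with $S$, the reflection and complex conjugation, and satisfies
\[
 |\mathcal M(\Xi,d)-\mathcal M(\Xi',d')|\le C\,\kappa*(|\Xi-\Xi'|+|d-d'|)\quad\text{on }\Z.
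\]
We use the same term when $\Xi$ is absent or is replaced by a scalar sequence.
\end{definition}

We decrease $\eps_0$ when needed. Cauchy's estimate shows that a regular map satisfies
\begin{equation}\label{eq:cauchy}
 |\mathcal M''[h,h']|\le C\|h\|_*\,\kappa*|h'|.
\end{equation}
Since $\mathcal M''$ is symmetric, either argument may be taken as $h$.

\begin{lemma}\label{lem:N}
The map $\cN$ is regular. With $A=\partial_\Xi\cN(0,0)$, we have
\begin{gather}
 |\tilde w-W|+\jz|\widetilde{\nabla w}-\nabla W|\le C\|\Xi\|_\infty\jz^{-1},\label{eq:wW}\\
 |(\partial_\Xi\cN(\Xi,d)-A)h|\le C(\|\Xi\|_\infty+N^{1/6}\|d\|_\infty)\,\kappa*|h|.\label{eq:sixth}
\end{gather}
\end{lemma}

\begin{proof}
We have $\Phi(x)-\Phi(x')=x-x'+O(\|Y\|_\infty|s-s'|)$, so \eqref{eq:wW} follows from \eqref{eq:conv}. Hence $|\tilde w+V-W|\le W/2$ on a small ball. The powers are then well defined, and $\cN$ is bounded and holomorphic. The symmetries follow from those of $W$, $\eta$ and $Z$.

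Let $\varrho(s)=\max_{|m-s|\le2}|\Xi-\Xi'|_m$. When $\Xi$ is replaced by $\Xi'$, the vector $X(s)-X(s')$ changes by at most $C|\int_s^{s'}\varrho|$. By Fubini's theorem, \eqref{eq:wtilde} then changes by at most
\[
 C\int|x-x'|^{-2-i}\langle z'\rangle^{-13/4}\varrho(s')\dd x'.
\]
Regularity now follows from $p-1>13/4$ and from the case $i=0$ of
\begin{equation}\label{eq:cell}
 \sup_{x\in Q_0}\int_{Q_j}\frac{\langle z'\rangle^{-13/4}\dd x'}{|x-x'|^{2+i}}+\sup_{x'\in Q_j}\int_{Q_0}\frac{\jz^{-2}\dd x}{|x-x'|^{3+i}}\le\frac{C_i}{(1+|j|)^{2+i}}.
\end{equation}
This elementary bound holds for all $j$ if $i=0$, and for $|j|\ge2$ if $i\ge1$.

For $d=0$, estimate \eqref{eq:sixth} follows from \eqref{eq:cauchy}. For the dependence on $V$, we use
\[
 \jz^{13/4}|(\tilde w+V)^{p-1}-\tilde w^{p-1}|\le C\jz^{21/4-p}|V|\le CN^{1/6}\|V\|_\infty
\]
in the first component, and $|(\tilde w+V)^p-\tilde w^p|\le C\jz^{1-p}|V|$ in the third.
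\end{proof}

The multipliers $c_m$ will be removed by conservation of momentum. For real $(\Xi,d)$ with $V\in C^1$, define the \emph{force}
\[
 f_m[V]=\int\varpi_m(\tilde w+V)^p\,J(\nabla\Phi)^{-\mathsf T}\nabla V\dd x.
\]
Put $\hat V=V\circ\Phi^{-1}$. The tensor $\nabla w\otimes\nabla w-\big(\frac12|\nabla w|^2-\frac1{p+1}(w+\hat V)^{p+1}\big)I$ is $O(\jz^{-4})$ on each slab. Its divergence is $(\Delta w+(w+\hat V)^p)\nabla w+(w+\hat V)^p\nabla\hat V$. Testing with $\varpi_m\circ\Phi^{-1}$ gives
\begin{equation}\label{eq:balance}
 \cF_m-\cF_{m-1}=f_m[V]+\int\varpi_m\big((\tilde w+V)^p-W^p-g\big)\widetilde{\nabla w}\,J\dd x.
\end{equation}
If $\cN(\Xi,d)=0$, the last integral is $-(I+O(\|\Xi\|_\infty))c_m$. We obtain the following lemma.

\begin{lemma}\label{lem:balance}
Let $(\Xi,d)$ be real and small, with $V\in C^1$. If $\cN(\Xi,d)=0$ and $F_m-F_{m-1}=f_m[V]$ for all $m$, then $c=0$ and $-\Delta w=(w+V\circ\Phi^{-1})^p$.
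\end{lemma}

\subsection{The linearized operator}
Put
\[
 c_*=2-2\cos k_*,\qquad H=D_2+c_*,\qquad\mathsf M=-\tau(I-2\alpha\,e_1\otimes e_1).
\]
The matrix $\mathsf M$ is invertible because $2\alpha\ne1$. The operator
\[
 A_1d:=\partial_d\cN(0,0)d=\Big(-PV,\ 0,\ \Big(e_1\int\eta_mW^pV-F_m\Big)_m\Big)
\]
makes sense for every bounded $V$. Neither $A$ nor $A_1$ depends on $N$. The operator $A$ is a convolution, $(A\Xi)_m=\sum_jA^{(j)}\Xi_{m-j}$. Its symbol $\hat A(k)=\sum_jA^{(j)}\ex^{-ijk}$ describes its action on sequences of quasi-momentum $k$. We use the same notation for the symbols of other kernels.

\begin{lemma}\label{lem:lin}
{\rm(i)} The operator $\hat A(0)$ is invertible, and the $Y$-component of $\hat A(0)^{-1}(0,0,F)$ is $\mathsf M^{-1}F$.

{\rm(ii)} There are convolution operators $B,E,E',\Pi$, with kernels $O(\kappa_j)$, which commute with reflection and conjugation and satisfy
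\[
 AB+E'\Pi=I,\qquad AE=E'H.
\]
Here $E$ and $E'$ act on scalar sequences, and $\Pi$ takes values in scalar sequences.

{\rm(iii)} Let $d=(V,F)$ have quasi-momentum $k_*$, with $V$ and $\nabla V$ bounded and $F_m-F_{m-1}=\int\varpi_mW^p\nabla V$. If $\Pi A_1d=0$, then $\int_{Q_0}PV\bar\psi=0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} \textit{The symbol at $k=0$.}
The map $g\mapsto P\,G*g$ is compact on the functions in $\X_{13/4}$ of a given quasi-momentum. Hence each $\hat A(k)$ is Fredholm of index zero.

For a small constant $Y\in\R^4$, let $W_Y$ be the rotated and rescaled string with period vector $e_1+Y$, and let $g_Y=W_Y^p\circ\Phi-W^p$. This function is even and periodic, and the corresponding $w$ is $W_Y$. By the divergence theorem, the flux of $W_Y$ is the same through all hyperplanes transverse to its axis. By scaling, it equals $-\tau|e_1+Y|^{-2\alpha}(e_1+Y)$. Differentiating $\cN((g_Y,Y,0),0)$ at $Y=0$, we get
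\[
 \hat A(0)(\dot g_Y,Y,0)=(0,0,\mathsf MY).
\]
Let $(g,Y,c)\in\ker\hat A(0)$ and $g'=g-\dot g_Y$. Then $g'-P\,G*g'=c\cdot Z$ in $Q_0$, and $\int g'Z/P=0$. Testing with $\nabla W=G*(P\nabla W)$ gives $c=0$. By Proposition~\ref{prop:string}(iii), $g'=b\cdot P\nabla W$ for some $b\in\C^4$, and the constraint gives $b=0$. Thus $\mathsf MY=0$, so the kernel is trivial. This proves (i).

\smallskip
\textbf{Step 2.} \textit{The symbol at $k\ne0$.}
Let $\Xi$ have quasi-momentum $k\notin2\pi\Z$. Adding a constant to $X$, we may assume that $X$ has quasi-momentum $k$, so that $Y_m=(\ex^{ik}-1)X(m)$. Put $g^\sharp=g-X\cdot P\nabla W$. By \eqref{eq:wtilde}, the linearization of $\tilde w$ is $G*g^\sharp+X\cdot\nabla W$. Using also the linearization of \eqref{eq:balance}, we see that $A\Xi=(R^1,R^2,R^3)$ is equivalent to
\begin{equation}\label{eq:tri}
 \begin{gathered}
 c_m=R^3_{m-1}-R^3_m-\int\varpi_mR^1\nabla W,\qquad X(m)=R^2_m-\int\frac{g^\sharp Z^m}P,\\
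 g^\sharp-P\,G*g^\sharp=R^1+\sum_mc_m\cdot Z^m.
 \end{gathered}
\end{equation}
Hence $\hat A(k)$ is invertible for all $k\in[-\pi,\pi]\setminus\{\pm k_*\}$.

\smallskip
\textbf{Step 3.} \textit{The poles.}
For $|j|\ge4$, the entries of $A^{(j)}$ depend on $j$ only through translates of $G$ and its derivatives. Thus \eqref{eq:cell} gives $\|D^iA^{(j)}\|\le C_i(1+|j|)^{-2-i}$ for all $i\ge0$. So $\hat A$ belongs to the class $\Sigma$ of Lemma~\ref{lem:symbol}, and in particular it is smooth for $k\ne0$.

At $k_*$, the operator $I-P\,G*$ has kernel $\C P\psi$, and its range is $\{g:\int_{Q_0}g\bar\psi=0\}$. Conjugation by $\ex^{iks}$ turns $G*$ into $G_k=(-\Delta_z+(k-i\partial_s)^2)^{-1}$, and $\partial_kG_k=-2G_k(k-i\partial_s)G_k$. The $k$-derivative of $I-PG_k$, applied to the kernel element and paired with the cokernel element, is therefore $2\operatorname{Im}\int_{Q_0}\bar\psi\psi_s\ne0$. By \eqref{eq:tri}, $\hat A^{-1}$ has a simple pole at $k_*$. Since $\hat H(k)=2\cos k-2\cos k_*$ has a simple zero there, $\hat H\hat A^{-1}$ extends smoothly, with a rank-one value $E_*\otimes\Pi_*$. Moreover, $\hat A(k_*)E_*=0$, and $\ker\Pi_*$ is the range of $\hat A(k_*)$.

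Reflection followed by conjugation is an antilinear involution that preserves each quasi-momentum and commutes with $A$. We may thus take $E_*$ and $\Pi_*$ invariant under it. Since $\sin k_*\ne0$, there are real, finitely supported kernels $E,\Pi$ with symbols $E_*,\Pi_*$ at $k_*$. Averaging them with their reflections does not change these values. Define
\[
 \hat B=\hat A^{-1}-\hat E\hat\Pi/\hat H,\qquad\hat E'=\hat A\hat E/\hat H.
\]
These symbols are smooth at $\pm k_*$, so they belong to $\Sigma$. Lemma~\ref{lem:symbol} gives (ii).

In (iii), we have $A_1d=A\Xi$ for some $\Xi$ of quasi-momentum $k_*$. An integration by parts shows that $(R^1,R^2,R^3)=A_1d$ satisfies $R^3_m-R^3_{m-1}=\int\varpi_mPV\nabla W$. Hence $c=0$ in \eqref{eq:tri}, and $PV$ lies in the range of $I-P\,G*$.
\end{proof}

\subsection{The scalar equation}
We can now solve $\cN=0$ up to one scalar equation per cell.

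\begin{proposition}\label{prop:red}
There are regular maps $\cZ(a,d)$, $\cK(a,d)$ and $\cA(d)$, where $a$, $\cK$ and $\cA$ are scalar sequences, such that
\begin{gather}
 \cN(\cZ(a,d),d)=E'\big(Ha-\cK(a,d)\big),\label{eq:red}\\
 |\partial_a\cK(a,d)h|\le C(\|a\|_\infty+N^{1/6}\|d\|_\infty)\,\kappa*|h|,\label{eq:Ka}\\
 c_*\cA(d)=\cK(\cA(d),d),\qquad\cA'(0)=-c_*^{-1}\Pi A_1.\label{eq:adiab}
\end{gather}
\end{proposition}

\begin{proof}
Let $\mathcal Q(\Xi,d)=A\Xi-\cN(\Xi,d)$. By \eqref{eq:sixth}, the contraction principle gives a unique small solution $\Xi=\cZ(a,d)$ of $\Xi=B\mathcal Q(\Xi,d)+Ea$. It is holomorphic and has the required symmetries. Two such solutions satisfy
\[
 |\Xi-\Xi'|\le C\eps_0\,\kappa*|\Xi-\Xi'|+C\kappa*(|a-a'|+|d-d'|).
\]
Iterating, and using $\kappa*\kappa\le C\kappa$, we see that $\cZ$ is regular. Put $\cK=\Pi\mathcal Q(\cZ,d)$. Then \eqref{eq:red} follows from Lemma~\ref{lem:lin}(ii), and \eqref{eq:Ka} follows from \eqref{eq:sixth}. The same contraction argument, based on \eqref{eq:Ka}, gives $\cA$.
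\end{proof}

\section{A closed string in a slowly varying field}\label{sec:inner}

We now consider strings that close up after $N$ periods. Set
\[
 \theta=N^{-\alpha},\qquad\delta=N^{1/2}\theta,\qquad\sigma=\delta^{1/2}/N.
\]
Since $\alpha>1/2$, we have $\delta\to0$ and $\delta/N\ll\sigma\ll1/N\ll\theta$. Given $M,r_0>0$, let $\mathcal V$ be the set of real functions $v$ on $\{|z|\le r_0\}$ that are $1$-periodic in $s$ and satisfy $\|v\|_{C^{1,1/2}}\le M$. We give it the $C^1$ topology.

The field $v$ will later depend on the strings. For this reason we state the result as a fixed point problem with parameter $v$.

\begin{proposition}\label{prop:inner}
For large $N$, there are a nonempty closed convex set $\mathcal C$ in a Banach space and a continuous map $\mathcal T:\mathcal V\times\mathcal C\to\mathcal C$ with relatively compact range. Each $\bx\in\mathcal C$ determines functions $w,\zeta,\omega,\mu$ on $\R^4$, which are $N$-periodic in $s$. These functions, together with $\nabla w$ and $\Delta\omega$, depend continuously on $\bx$, locally uniformly in $\R^4$. The following properties hold uniformly in $\bx$ as $N\to\infty$.
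\begin{itemize}
\item[(a)] We have $0<w\le C$. With $\rho_0=\int_{Q_0}W^p$,
\[
 \Big|\nabla^i\Big(w-\frac{\rho_0}{4\pi|z|}\Big)\Big|\le o(1)|z|^{-1-i}\quad\text{for }|z|\ge\tfrac12N^{1/2},\ i=0,1.
\]
\item[(b)] We have $0\le\zeta\le1$, $\zeta=1$ for $|z|\le\frac12N^{1/2}$, and $\zeta=0$ for $|z|\ge3N^{1/2}$.
\item[(c)] The functions $\omega,\mu$ are smooth, nonnegative and $N$-periodic in $x_2$, and
\[
 \omega+N^2|\Delta\omega+\mu|=o(\theta).
\]
They are supported in the set where $|y|\le3N^{2/3}$ and where $x_1$ or $x_1-x_2$ is within $N/7$ of $N\Z$. Moreover, $\mu$ is a sum of two smooth nonnegative functions with the same periods, one constant in the direction $e_2$ and the other in the direction $e_1+e_2$.
\item[(d)] If $\mathcal T(v,\bx)=\bx$, then $-\Delta w=|w+\zeta\,(\theta v(\cdot/N)+\omega)|^p$ in $\R^4$.
\end{itemize}
\end{proposition}

\subsection{The control lines}
Choose $s$ with $\psi(s,\cdot)\ne0$. This function is radial and integrable, so its Fourier transform does not vanish identically on any plane through the origin. Hence $\int_{\Gamma_0}\psi\ne0$ for some line $\Gamma_0$ parallel to $e_2$. Put $\Gamma_{j+4}=-\Gamma_j$ for $1\le j\le4$.

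For $0\le j\le8$, let $\varphi_j\ge0$ be a smooth function of $\dist(\cdot,\Gamma_j)$, supported in a thin tube, with integral one on each cross-section. We use the same profile for all $j$. Let $\Lambda_j=G*\varphi_j$. If the tubes are thin enough, then $\int\varphi_0\bar\psi\ne0$, and the vectors
\[
 n_j=\int W^p\nabla\Lambda_j=-\int\varphi_j\nabla W,\qquad1\le j\le4,
\]
form a basis. With the same definition, $n_{j+4}=-n_j$. Taking positive and negative parts of coordinates, we write each $\bt\in\R^4$ as $\sum_{j=1}^8t_jn_j$, with $0\le t_j\le C|\bt|$ continuous in $\bt$.

Fix a smooth cutoff $0\le\chi\le1$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
\[
 \zeta_N=\chi(|z|/N^{1/2}),\qquad\Lambda_j^N=\chi\big(\dist(\cdot,\Gamma_j)/N^{2/3}\big)\Lambda_j.
\]
Then
\begin{equation}\label{eq:Lam}
 |\nabla^i\Lambda_j^N|\le C_i(1+\dist(\cdot,\Gamma_j))^{-1-i},\qquad|\Delta\Lambda_j^N+\varphi_j|\le CN^{-2}.
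\end{equation}

The line $\Gamma_0$ will control the oscillation. Let $d^0=(\Lambda_0,F^0)$, where $F^0_m-F^0_{m-1}=\int\varpi_mW^p\nabla\Lambda_0$. Then $|Dd^0|_m\le C(1+|m|)^{-2}$, so
\[
 \sh:=-c_*^{-1}\Pi A_1D_2d^0
\]
is a real sequence in $\ell^1(\Z)$. We claim that
\begin{equation}\label{eq:hk}
 \hat\sh(k_*)\ne0.
\end{equation}
Otherwise Lemma~\ref{lem:lin}(iii) applies to $(V,F)=\sum_m\ex^{ik_*m}S^{-m}D_2d^0$. Green's formula then gives
\[
 0=\int_{Q_0}PV\bar\psi=\int_{Q_0}(-\Delta V)\bar\psi=-c_*\int\varphi_0\bar\psi,
\]
a contradiction.

\subsection{Proof of Proposition~\ref{prop:inner}}
For an $N$-periodic sequence, $\|\cdot\|_1$ denotes the sum of the cell norms over one period, and a bar denotes the mean. Let $\mathcal C$ be the set of real $\bx=(\Xi,\bt,\bar F,\mathbf r)$, where $\bt,\bar F\in\R^4$, and where $\Xi=(g,Y,c)$ and the scalar sequence $\mathbf r$ are $N$-periodic, such that
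\[
 |\bt|\le C_1\theta,\qquad|\bar F|\le C_2\theta,\qquad\|\Xi\|_\infty\le C_3\theta,\quad\bar Y=0,\qquad\|\mathbf r\|_1\le\sigma.
\]
The constants $C_1,C_2,C_3$ are chosen in Step 6, and $N$ is taken large afterwards. Constants denoted by $C_M$ do not depend on them. All estimates are uniform on $\mathcal V\times\mathcal C$.

Let $\Phi$ and $w$ be given by $\Xi$. Since $\bar Y=0$, the function $X$ is $N$-periodic and $|X|\le CN\theta=o(N^{1/2})$. For an $N$-periodic $V$ we put $d[V]=(V,F)$, where $F$ is the periodic sequence with mean $\bar F$ and
\[
 F_m-F_{m-1}=f_m[V]-\bar f[V].
\]

\smallskip
\textbf{Step 1.} \textit{The slowly varying data.}
Fix a smooth $1$-periodic $\vartheta\ge0$ of mean one, supported in $[-\frac18,\frac18]+\Z$. Define
\[
 \omega^{\rm s}=\sum_{j=1}^8\sum_{m\in\Z}\frac{t_j}N\vartheta\Big(\frac mN\Big)\Lambda_j^N(\cdot-\Phi(me_1)),\qquad h=(\theta v(\cdot/N)+\omega^{\rm s})\circ\Phi,
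\]
and put $V^{\rm s}=\zeta_Nh$ and $d^{\rm s}=d[V^{\rm s}]=(V^{\rm s},F^{\rm s})$. We claim that
\begin{equation}\label{eq:slow}
 \begin{gathered}
 \|V^{\rm s}\|_\infty\le C_M\theta,\qquad\|Dd^{\rm s}\|_\infty\le C_M(1+C_1)\frac\theta N,\qquad\|D_2d^{\rm s}\|_\infty\le\frac{C\delta}{N^2},\\
 |N\bar f[V^{\rm s}]-\bt|\le C_M\theta.
 \end{gathered}
\end{equation}

One of the linear forms $x_1$ and $x_1-x_2$ is constant on $\Gamma_j$. Both increase by at least $\frac12$ from $\Phi(me_1)$ to $\Phi((m+1)e_1)$. By \eqref{eq:Lam}, the sum over $m$ of $|\nabla^i\Lambda_j^N(\cdot-\Phi(me_1))|$ is thus $O(\log N)$ for $i=0$ and $O(1)$ for $i=1,2$. If we replace $(x,m)$ by $(x+e_1,m+1)$, then $\Phi(x)-\Phi(me_1)$ and $\nabla\Phi(x)$ change by $O(\theta)$, and the coefficients in $\omega^{\rm s}$ change by $O(\theta/N^2)$. Hence $\omega^{\rm s}\le C\theta N^{-1}\log N$ and, for $|z|\le2N^{1/2}$,
\begin{equation}\label{eq:h}
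 |h|\le C_M\theta,\qquad|\nabla h|\le C_M(1+C_1)\frac\theta N,\qquad|D\nabla h|\le C\Big(\frac\theta{N^{3/2}}+\frac{\theta^2}N\Big)\le\frac{C\delta}{N^2}.
\end{equation}
This gives the bounds on $V^{\rm s}$ and its differences, and also $|D\nabla V^{\rm s}|\le C\delta N^{-2}$. Since $\int\jz^{-p}|\nabla\zeta_N|\dd z\le C/N$, we have
\begin{equation}\label{eq:gradV}
 \int\varpi_m\jz^{-p}|\nabla V^{\rm s}|\le C_M(1+C_1)\theta/N.
\end{equation}
This bounds $f_m[V^{\rm s}]$. By \eqref{eq:wW},
\[
 f_m[V^{\rm s}]=\int\varpi_m(W+V^{\rm s})^p\nabla V^{\rm s}+O(\theta^2/N).
\]
Since $|D(W+V^{\rm s})^p|\le C\jz^{-p}\delta/N$, it follows that $|Df[V^{\rm s}]|\le C\delta N^{-2}$.

Finally, $N\bar f[V^{\rm s}]$ is the integral of $W^p\nabla V^{\rm s}$ over one period $0<s<N$, up to $O(\delta\theta)$. The term with $v$ contributes at most $C_M\theta$. The term with $\omega^{\rm s}$ contributes $\bt+o(\theta)$, because
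\[
 \int W^p\zeta_N\,(\nabla\Lambda_j^N)\big(\Phi(x+me_1)-\Phi(me_1)\big)\dd x\to n_j
\]
uniformly in $m$. This follows by dominated convergence, first in $s$ and then in $z$, since the $s$-integral of the modulus of the last factor is bounded. So \eqref{eq:slow} holds.

\smallskip
\textbf{Step 2.} \textit{The local frequency.}
For each $m$, let $d^{(m)}$ be the constant sequence $(h(me_1)\zeta_N,F^{\rm s}_m)$. It is invariant under reflection. Hence $\partial_a\cK(\cA(d^{(m)}),d^{(m)})$ is the convolution with a real even kernel $q^{(m)}$. By \eqref{eq:Ka}, and by \eqref{eq:cauchy} with its first argument in the $a$-direction,
\[
 |q_j^{(m)}|\le CN^{-1/3}\kappa_j,\qquad\sum_j|q_j^{(m+1)}-q_j^{(m)}|\le C\theta/N.
\]
In particular $\sum_{|j|\le N}|jq_j^{(m)}|=o(1)$. The equation
\[
 2\cos k-2\cos k_*=\sum_{|j|\le N}q_j^{(m)}\cos jk
\]
therefore has a unique root $k_m$ near $k_*$, and
\begin{equation}\label{eq:km}
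 |k_m-k_*|\le CN^{-1/3},\qquad|k_{m+1}-k_m|\le C\theta/N.
\end{equation}
Put $(H_Na)_m=a_{m+1}+a_{m-1}-2a_m\cos k_m$. We claim that every $N$-periodic $a$ satisfies
\begin{equation}\label{eq:wkb}
 \sum_{m=1}^N\big|(Ha-q^{(m)}*a-H_Na)_m\big|\le o(1)\big(\|a\|_\infty+\|H_Na\|_1\big).
\end{equation}

Fix $m$ and let $\pi_j=a_{m+j}+a_{m-j}-2a_m\cos jk_m$. Then $\pi_0=0$ and $\pi_1=(H_Na)_m$. For $j\ge1$,
\[
 |\pi_{j+1}+\pi_{j-1}-2\pi_j\cos k_m|\le|H_Na|_{m+j}+|H_Na|_{m-j}+Cj\frac\theta N\|a\|_\infty.
\]
Lemma~\ref{lem:rec} with constant coefficients, together with $|\pi_j|\le4\|a\|_\infty$, gives
\[
 |\pi_j|\le C\sum_{|i|<j}|H_Na|_{m+i}+C\min\{1,j^2\theta/N\}\|a\|_\infty.
\]
By the choice of $k_m$, the $m$th term of \eqref{eq:wkb} is at most $\sum_{j=1}^N|q_j^{(m)}\pi_j|+\|a\|_\infty\sum_{|j|>N}|q_j^{(m)}|$. The left-hand side of \eqref{eq:wkb} is thus bounded by
\[
 CN^{2/3-\gamma}\|H_Na\|_1+CN^{2/3}(\theta/N)^{\gamma/2}\|a\|_\infty.
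\]
Since $\theta/N\le N^{-3/2}$ and $3\gamma/4>2/3$, the claim follows.

\smallskip
\textbf{Step 3.} \textit{Control of the oscillation.}
Choose $m_0$ so that every complex number is a nonnegative combination of the $\ex^{-ik_*m}$, $0\le m\le m_0$. The coefficients can be chosen continuous and positively homogeneous. We construct $N$-periodic real sequences $a^1$ and $b\ge0$, with $b$ supported in $\{0,\dots,m_0\}+N\Z$, such that
\begin{equation}\label{eq:ctrl}
 \|a^1\|_\infty+\|b\|_1\le C\sigma,\qquad\|H_Na^1+\sh*b-\mathbf r\|_1=o(\sigma).
\end{equation}

First solve $(H_Na')_m=\mathbf r_m$ for $1\le m\le N-2$, with $a'_0=a'_1=0$, and extend $a'_0,\dots,a'_{N-1}$ periodically. By \eqref{eq:km} and Lemma~\ref{lem:rec}, $\|a'\|_\infty\le C\sigma$. Thus $\mathbf r-H_Na'$ is the periodization of a sequence $\mathbf r'=O(\sigma)$ supported in $\{-1,0\}$.

Let $\sh_N$ be the restriction of $\sh$ to $|m|\le N^{1/4}$. By \eqref{eq:hk}, there is $b'\ge0$ of size $O(\sigma)$, supported in $\{0,\dots,m_0\}$, such that $\varrho=\mathbf r'-\sh_N*b'$ satisfies $\hat\varrho(k_*)=0$. Then
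\[
 a''_m=\sum_{j<m}\frac{\sin k_*(m-j)}{\sin k_*}\varrho_j
\]
solves $Ha''=\varrho$, is $O(\sigma)$, and vanishes for $|m|\ge2N^{1/4}$. By \eqref{eq:km}, the $\ell^1$ norm of $(H_N-H)a''$ is $O(N^{-1/12}\sigma)$. Let $b$ be the periodization of $b'$, and let $a^1$ be $a'$ plus the periodization of $a''$. Since $\sh_N\to\sh$ in $\ell^1$, we obtain \eqref{eq:ctrl}.

\smallskip
\textbf{Step 4.} \textit{The full data.}
Define
\[
 \omega^{\rm o}=\sum_mb_m\Lambda_0^N(\cdot-\Phi(me_1)),\qquad V^{\rm o}=\zeta_N\,\omega^{\rm o}\circ\Phi,\qquad V=V^{\rm s}+V^{\rm o},\qquad d=d[V].
\]
With $d_N^0=(\zeta_N\Lambda_0,F^0)$, we claim that
\begin{equation}\label{eq:full}
 \|d-d^{\rm s}\|_\infty+\|D(d-d^{\rm s})\|_1+\|f[V]-f[V^{\rm s}]\|_1\le C\sigma,\qquad\|D_2d-b*D_2d_N^0\|_1=o(\sigma).
\end{equation}

Since $\Gamma_0$ is parallel to $e_2$, we have $|\nabla^i\Lambda_0^N|\le C(1+|s|)^{-1-i}$. Hence $\|\omega^{\rm o}\circ\Phi\|_\infty\le C\sigma$ and $\|\omega^{\rm o}\circ\Phi\|_1\le C\sigma\log N$. For $|z|\le2N^{1/2}$,
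\[
 \big|\nabla\big[\Lambda_0^N(\Phi(x)-\Phi(me_1))-\Lambda_0(x-me_1)\big]\big|\le C\,\frac{\theta+\mathbf 1_{\{|s-m|\ge N^{2/3}/2\}}}{(1+|s-m|)^2}.
\]
It follows that $\|DV^{\rm o}-b*D(\zeta_N\Lambda_0)\|_1=o(\sigma)$.

We next compare $f[V]$ with $f[V^{\rm s}]$. By \eqref{eq:gradV}, the change in the factor multiplying $\nabla V^{\rm s}$ contributes $O(\delta\sigma N^{-1}\log N)$ in $\ell^1$. The part of $\nabla V^{\rm o}$ containing $\nabla\zeta_N$ contributes $O(\sigma N^{-1}\log N)$. In the remaining term we use the last display and $(\tilde w+V)^p=(1+O(\delta))W^p$, and we drop $\zeta_N$ at a cost $o(\sigma)$. We obtain
\[
 \Big\|f[V]-f[V^{\rm s}]-b*\Big(\int\varpi_mW^p\nabla\Lambda_0\Big)_m\Big\|_1=o(\sigma).
\]
The means $\bar f$ do not appear in $D_2d$, and $\|D_2d^{\rm s}\|_1\le C\delta/N=o(\sigma)$. This proves \eqref{eq:full}.

\smallskip
\textbf{Step 5.} \textit{The error in the scalar equation.}
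Put $a=\cA(d)+a^1$. We claim that
\begin{equation}\label{eq:res}
 \|Ha-\cK(a,d)-\mathbf r\|_1=o(\sigma).
\end{equation}
By \eqref{eq:adiab},
\[
 Ha-\cK(a,d)=D_2\cA(d)+Ha^1-\big[\cK(\cA(d)+a^1,d)-\cK(\cA(d),d)\big].
\]
By \eqref{eq:slow} and \eqref{eq:full}, we have $\|d\|_\infty+\|Dd\|_1\le C\theta$ and $\|Dd\|_\infty+\|D_2d\|_1\le C\sigma$. Since $D_2\cA(d)=\cA(Sd)+\cA(S^{-1}d)-2\cA(d)$, Taylor's formula and \eqref{eq:cauchy} give
\[
 \|D_2\cA(d)-\cA'(0)D_2d\|_1\le CN^{1/2}\big(\|Dd\|_\infty\|Dd\|_1+\|d\|_\infty\|D_2d\|_1\big)\le C\delta\sigma.
\]
Also $A_1D_2(d^0-d_N^0)\to0$ in $\ell^1$, because $\jz^{13/4}P\to0$ as $|z|\to\infty$. Thus $\|D_2\cA(d)-\sh*b\|_1=o(\sigma)$.

By \eqref{eq:slow}, \eqref{eq:h} and \eqref{eq:full},
\[
 |d-d^{(m)}|_{m+j}\le C\sigma+C\theta\min\{1,|j|/N\}.
\]
Hence $(\kappa*|d-d^{(m)}|)_m\le C(\sigma+\theta N^{-\gamma})=o(1/N)$. We use \eqref{eq:cauchy} with first argument $(a^1,0)$. It shows that the $m$th entry of the bracket above is $(q^{(m)}*a^1)_m+o(\sigma/N)$. Now \eqref{eq:res} follows from \eqref{eq:wkb} and \eqref{eq:ctrl}.

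\smallskip
\textbf{Step 6.} \textit{The map $\mathcal T$.}
Let $\Xi'=(g',Y',c')=\cZ(a,d)$, and define
\[
 \mathcal T(v,\bx)=\Big((g',Y'-\overline{Y'},c'),\ \ \bt-N\bar f[V],\ \ \bar F-\mathsf M\overline{Y'},\ \ \mathbf r-Ha+\cK(a,d)\Big).
\]
The last component is $o(\sigma)$ by \eqref{eq:res}. The second is at most $C_M\theta$ by \eqref{eq:slow} and \eqref{eq:full}, and this fixes $C_1$. By \eqref{eq:red}, \eqref{eq:res} and \eqref{eq:cauchy},
\[
 \|A\Xi'+A_1d\|_\infty\le C(\sigma+\delta\theta)=o(\theta).
\]
We take the mean and apply Lemma~\ref{lem:lin}(i). This gives $|\bar F-\mathsf M\overline{Y'}|\le C_M\|V\|_\infty+o(\theta)\le C_M\theta$, which fixes $C_2$. Finally, $\|\Xi'\|_\infty\le C_M(1+C_1+C_2)\theta$ by \eqref{eq:slow} and the regularity of $\cZ$ and $\cA$. This fixes $C_3$, and $\mathcal T$ maps into $\mathcal C$.

All the constructions above are continuous in $(v,\bx)$. For fixed $N$, the pair $(a,F)$ stays in a bounded finite-dimensional set, and $V$ stays bounded in $C^1$. Hence the range of $\mathcal T$ is relatively compact.

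Put $\zeta=\zeta_N\circ\Phi^{-1}$ and $\omega=\omega^{\rm s}+\omega^{\rm o}$. Define $\mu$ by the same sums as $\omega$, with $\varphi_j$ in place of $\Lambda_j^N$. The asymptotics in (a) hold for $W$, because $W=G*W^p$. Properties (a) and (b) then follow from \eqref{eq:wW} and $|X|=o(N^{1/2})$. By \eqref{eq:Lam}, $N^2|\Delta\omega+\mu|\le C(\theta N^{-1/3}+\sigma)$. The rest of (c) follows from the definitions and the bounds in Steps 1 and 4.

At a fixed point we have $\overline{Y'}=0$, $\Xi'=\Xi$, $\bar f[V]=0$ and $Ha=\cK(a,d)$. Then $\cN(\Xi,d)=0$ by \eqref{eq:red}, and Lemma~\ref{lem:balance} gives (d).\qed

\begin{remark}\label{rem:nok}
If $k_*$ does not exist, then $\hat A(k)$ is invertible for every $k$. We take $B=A^{-1}$ and $E=E'=\Pi=0$, so that $\cN(\cZ(0,d),d)=0$. The proof then consists of Steps 1 and 6, with $a=0$, $\omega^{\rm o}=0$, and without the unknown $\mathbf r$.
\end{remark}

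\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:approx}}\label{sec:proof}

A function on $\R^4_+$ is called \emph{periodic} if it is invariant under a subgroup of finite index of $\Z^2\times\{0\}$. A \emph{ridge} is a smooth nonnegative periodic function that is constant in some rational direction of the $(x_1,x_2)$-plane and vanishes for $y$ outside a compact subset of $\R^2_+$.

\subsection{The outer problem}
Let $\Omega=(\R/L\Z)^2\times\R^2_+$. Let $\mathcal Y$ be the space of continuous functions on $\Omega$ with finite norm $\sup|v|/\phi$. A computation gives
\begin{equation}\label{eq:phi}
 -\Delta\phi\ge\tfrac7{16}(1+|y|^2)^{-1}\phi,\qquad(1+|y|^2)\phi^{p-1}\to0\quad\text{as }|y|\to\infty\text{ or }x_4\to0.
\end{equation}
With $\phi$ as a barrier, the Dirichlet Green operator $\cG$ of $\Omega$ maps $\{f:|f|\le C(1+|y|^2)^{-1}\phi\}$ boundedly into $\mathcal Y$. For each compact $K\subset\Omega$, it maps $L^8(K)$ compactly into $\mathcal Y$. This follows from interior estimates near $K$ and the maximum principle outside $K$.

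The linearized equation need not be invertible. The next lemma compensates for this by a small source in a prescribed region.

\begin{lemma}\label{lem:outer}
Let $u\in\mathcal Y$ be smooth and positive, and let $\mathsf D\Subset\R^2_+$ be a disc. There is a finite-dimensional space $\mathcal S$ of real trigonometric polynomials in $(x_1,x_2)$, with coefficients in $C_c^\infty(\mathsf D)$, with the following property. For all small $\xi\in\mathcal Y$ there is $(v,\mu_0)\in\mathcal Y\times\mathcal S$, continuous in $\xi$ and equal to $(u,0)$ at $\xi=0$, such that
\[
 v-u=\cG(|v|^p-u^p+\mu_0)+\xi.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:phi}, the map $v\mapsto\cG|v|^p$ is $C^1$ on $\mathcal Y$. Its derivative $T=\cG(pu^{p-1}\,\cdot)$ at $u$ is a norm limit of similar operators with compactly supported potentials. Hence $T$ is compact, and the range of $I-T$ is closed and of finite codimension.

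Let $l\in\mathcal Y^*$ vanish on this range, and on $\cG\mu_0$ for all trigonometric polynomials $\mu_0$ with coefficients in $C_c^\infty(\mathsf D)$. The distribution $\Psi=l\circ\cG$ solves $-\Delta\Psi=pu^{p-1}\Psi$ in $\Omega$ and vanishes for $y\in\mathsf D$. By unique continuation, $\Psi=0$. Therefore $l=l\circ T=0$. So finitely many functions $\cG\mu_0$ span a complement of the range, and the implicit function theorem applies.
\end{proof}

\subsection{Removal of one ridge}

\begin{proposition}\label{prop:step}
Let $R,\eps>0$. Let $u$ be smooth and periodic, with $0<u\le C\phi$ and
\[
 -\Delta u=u^p+\nu_1+\nu_2+\nu_3.
\]
Assume that $\nu_1$ is a ridge, that $\nu_2=\nu_2(y)\not\equiv0$ is a ridge vanishing for $|y|\le R$, and that $\nu_3\ge0$. Then there is a smooth periodic $u'$, with $0<u'\le C'\phi$, such that
\[
 -\Delta u'=(u')^p+\nu'+\nu_3,
\]
where $\nu'$ is a finite sum of ridges vanishing in $B_R$. Moreover, $u'=v+w'$, where
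\[
 |v-u|\le\eps\phi,\qquad w'\ge0,\qquad\sup_x\int_{B_1(x)\cap\R^4_+}w'\le\eps,
\]
and $w'=0$ at every point of $B_R$ whose distance to $\supp\nu_1$ is at least $1$.
\end{proposition}

\begin{proof}
After a rotation of the $(x_1,x_2)$-plane, $\nu_1$ depends only on $z=(x_2,y)$. Passing to a sublattice, we may assume that all the data are defined on $\Omega=(\R/L\Z)^2\times\R^2_+$, with $L\ge20R$. Let $K\subset\Omega$ be the product of the torus with a closed rectangle, containing $\supp\nu_1$ in its interior. We apply Lemma~\ref{lem:outer} with a disc $\mathsf D$ on which $\inf\nu_2>0$. We shall let $N\to\infty$, with
\[
 \ell=L/N,\qquad\rho=\rho_0\ell^{1-\alpha}.
\]

\smallskip
\textbf{Step 1.} \textit{The positions of the strings.}
Choose integers $N_1\to\infty$ such that $b=L/N_1$ satisfies $\rho/b^3\to1+\max\nu_1$. Consider the points
\[
 b\,(i_1,\ i_2+i_1/N_1,\ i_3),\qquad0\le i_1<N_1,\quad i_2,i_3\in\Z.
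\]
Divide $(\R/L\Z)\times\R^2$ into cubes $Q$ of side comparable to $b^{1/2}$, and keep $\lfloor\rho^{-1}\int_Q\nu_1\rfloor$ of these points in each cube. We obtain $O(1/\rho)$ points $z^i=(x_2^i,y^i)$, within $o(1)$ of $\supp\nu_1$, such that
\begin{equation}\label{eq:pts}
 \rho\sum_i\delta_{z^i}\rightharpoonup\nu_1,\qquad|z^i-z^j|\ge b,\qquad|y^i-y^j|\ge b^2/L\gg N^{-1/3}\quad(i\ne j).
\end{equation}
The last relation uses $1-\alpha<1/2$. Choose $x_1^i$ such that both $x_1^i$ and $x_1^i-x_2^i$ are at distance at least $L/4$ from $L\Z$. Put $x^i=(x_1^i,z^i)$ and $\chi_i=\chi(5|z-z^i|/b)$. The $\chi_i$ have disjoint supports.

\smallskip
\textbf{Step 2.} \textit{The error of the ansatz.}
Let $\mathcal V_0$ be the closed ball of radius $M_0$ in $C^{1,1/2}(K)$, with the $C^1$ topology. The number $M_0$ is chosen in Step 3. For $v\in\mathcal V_0$, the functions $v_i(x)=L^\alpha v(x^i+Lx)$ belong to a fixed set $\mathcal V$ as in Section~\ref{sec:inner}. For each $i$ take $\bx_i\in\mathcal C$, and rescale the corresponding functions:
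\[
 (w_i,\omega_i,\zeta_i,\mu_i)(x)=(\ell^{-\alpha}w,\ \ell^{-\alpha}\omega,\ \zeta,\ \ell^{-\alpha-2}\mu)\Big(\frac{x-x^i}\ell\Big).
\]
We regard $\chi_iw_i$, $\zeta_i$, $\omega_i$ and $\mu_i$ as functions on $\Omega$, supported in $K$. By Proposition~\ref{prop:inner}(c), $\omega_i$ and $\Delta\omega_i+\mu_i$ are uniformly $o(1)$. Also $\omega_i$ and $\mu_i$ vanish in $B_R$, since $\frac14-\frac1{10}>\frac17$. By \eqref{eq:pts}, the support of $\omega_i$ meets neither that of $\omega_j$ nor that of $\zeta_j$ when $j\ne i$.

Put $w'=\sum_i(\chi_iw_i+\omega_i)$ and $h=h_1+h_2+\sum_i(\Delta\omega_i+\mu_i)$, where
\[
 h_1=|v+w'|^p-|v|^p-\sum_i\chi_i|w_i+\zeta_i(v+\omega_i)|^p,\qquad h_2=\sum_i(2\nabla\chi_i\cdot\nabla w_i+w_i\Delta\chi_i).
\]
We claim that, uniformly in $v$ and $(\bx_i)$,
\begin{equation}\label{eq:hom}
 \|h\|_{L^8}\le C_0+o(1),\qquad\|\cG(h-\nu_1)\|_{\mathcal Y}=o(1),\qquad\|w'\|_{L^1(\Omega)}=o(1),
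\end{equation}
with $C_0$ independent of $M_0$.

In the cores $|z-z^i|\le\frac12LN^{-1/2}$ we have $h_1=-|v|^p$. Their total volume is $O(\rho^{-1}N^{-3/2})$, which is $O(1/N)$. In the rest of $\supp\chi_i$, the function $w_i$ is comparable to $\rho/|z-z^i|$. In particular $w_i\le C/\delta$ there, and $w_i\ge1$ where $\zeta_i\ne0$. Hence $|h_1|\le C(w_i+w_i^p)+o(1)$ on that set. Outside the supports of the $\chi_i$ we have $h_1=o(1)$. Since $\delta^{-8p}\le N^{2/5}$,
\[
 \int_\Omega|h_1|^8\le CN^{-1}\delta^{-8p}+o(1)=o(1).
\]
By Proposition~\ref{prop:inner}(a),
\[
 h_2=\sum_i\rho\,b^{-3}\Psi\big((z-z^i)/b\big)+o(1),\qquad\Psi=\Delta_z\Big(\frac{\chi(5|z|)-1}{4\pi|z|}\Big).
\]
Here $\Psi\in C_c^\infty(\R^3)$ and $\int\Psi=1$. The sum is bounded independently of $M_0$, and it converges weakly to $\nu_1$ by \eqref{eq:pts}. The first two assertions of \eqref{eq:hom} follow, the second by the compactness of $\cG$. For the third, we have $\int_\Omega w'\le C(\ell^{-\alpha}/N+b^2)+o(1)$.

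\smallskip
\textbf{Step 3.} \textit{The fixed point.}
Let $(v',\mu_0)$ be given by Lemma~\ref{lem:outer} with $\xi=\cG(h-\nu_1)$. Then $v'\to u$ in $\mathcal Y$, $\mu_0\to0$, and
\begin{equation}\label{eq:vprime}
 -\Delta v'=|v'|^p+h+\mu_0+\nu_2+\nu_3.
\end{equation}
By \eqref{eq:hom}, interior estimates and the embedding $W^{2,8}\subset C^{1,1/2}$, the norm of $v'$ in $C^{1,1/2}(K)$ is bounded, for large $N$, by a constant independent of $M_0$. We take this constant as $M_0$. The map
\[
 (v,(\bx_i))\mapsto\big(v'|_K,(\mathcal T(v_i,\bx_i))\big)
\]
sends $\mathcal V_0\times\prod_i\mathcal C$ continuously into a relatively compact subset of itself. By Schauder's theorem it has a fixed point.

At this point we extend $v$ by $v'$ and put $u'=v+w'$. Proposition~\ref{prop:inner}(d) gives $-\Delta w_i=|w_i+\zeta_i(v+\omega_i)|^p$ on $\supp\chi_i$. Together with \eqref{eq:vprime}, this yields
\[
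 -\Delta u'=|u'|^p+\nu'+\nu_3,\qquad\nu'=\nu_2+\mu_0+\sum_i\mu_i.
\]
Each $\mu_i$ is a sum of two ridges. The function $\mu_0$ is a sum of a fixed number $m$ of terms $\operatorname{Re}\big(c_j(y)\ex^{2\pi i\,j\cdot(x_1,x_2)/L}\big)$, with $j\in\Z^2$. For large $N$, adding $\nu_2/m$ to each term makes it a ridge. All these ridges vanish in $B_R$.

The function $u'$ is smooth by elliptic regularity, and $|u'|\le C'\phi$. Since $-\Delta u'\ge\nu'\not\equiv0$, the maximum principle gives $u'>0$. The remaining assertions hold for large $N$, by \eqref{eq:hom} and the location of the supports.
\end{proof}

\subsection{Completion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:approx}]
We may assume that $u_0-\eps\phi$ is positive somewhere. Using a locally finite partition of unity, write $\nu_0=\sum_{j\ge1}\nu^j(y)$, where the $\nu^j$ are nonzero ridges whose supports in $\R^2_+$ tend to infinity. We give $\nu^j$ the label $j$.

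We construct periodic supersolutions $u_j$ by induction. The defect $-\Delta u_j-u_j^p$ will be the sum of all but finitely many of the $\nu^i$ and of finitely many other labelled ridges. Given $u_{j-1}$, let $\nu_1$ be a ridge of smallest label in its defect. Let $\nu_2$ be another one of the remaining $\nu^i$, vanishing for $|y|\le j$. We apply Proposition~\ref{prop:step} with $R=j$ and with tolerance $\eps_j=2^{-j}\eps/(1+|B_1|)$. This gives $u_j$, and we give the new ridges the label $j$.

Each label is carried by finitely many ridges, and no ridge of label at most $j$ is created after step $j$. Hence every ridge is removed after finitely many steps. Given $R>0$, only finitely many ridges ever meet $B_{R+1}$. For all large $j$ we therefore have
\[
 -\Delta u_j=u_j^p,\qquad|u_{j+1}-u_j|\le\eps_{j+1}\phi\qquad\text{in }B_R\cap\R^4_+.
\]
Thus $u_j$ converges locally uniformly in $\overline{\R^4_+}$ to a nonnegative classical solution $u$ of \eqref{eq:LE}. Summing the estimates of Proposition~\ref{prop:step}, and using $\phi\le1$, we obtain the two inequalities of the theorem. The first shows that $u\not\equiv0$, so $u>0$ by the strong maximum principle.
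\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By \eqref{eq:phi}, we have $-\Delta(c\phi)\ge2(c\phi)^p$ for small $c>0$. Choose a smooth $\nu_0(y)$ with $0\le\nu_0\le(c\phi)^p$, whose support is an unbounded subset of $\{x_4\ge1\}$. Monotone iteration between $0$ and $c\phi$ gives a solution of $-\Delta u_0=u_0^p+\nu_0$ in $\R^2_+$ with $0<u_0\le c\phi$. Theorem~\ref{thm:approx} now gives a positive solution of \eqref{eq:LE} for $n=4$. For $n>4$, we extend it as a function independent of the other tangential variables.
\end{proof}

\appendix
\section{Two standard lemmas}

Let $\Sigma$ be the class of continuous, $2\pi$-periodic, operator-valued functions $\hat B$ that are smooth outside $2\pi\Z$ and satisfy $\|\partial_k^i\hat B(k)\|\le C_i|k|^{\gamma-i}$ for $i\ge1$ and $0<|k|\le\pi$. By Leibniz's rule, these bounds are preserved by products, and by inversion near $0$ when $\hat B(0)$ is invertible.

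\begin{lemma}\label{lem:symbol}
If $\|D^iB^{(j)}\|\le C_i(1+|j|)^{-1-\gamma-i}$ for all $i\ge0$, then $\sum_jB^{(j)}\ex^{-ijk}$ belongs to $\Sigma$. The Fourier coefficients of any $\hat B\in\Sigma$ are $O(\kappa_j)$.
\end{lemma}

\begin{proof}
Split the series by a smooth dyadic partition. By summation by parts, the $i$th derivative of the piece with $|j|\sim2^l$ is bounded by $C2^{l(i-\gamma)}(1+2^l|k|)^{-i-1}$. Summing over $l$ gives the first assertion.

For the second, note that $\|\hat B(k)-\hat B(0)\|\le C|k|^\gamma$. In the integral for the $j$th coefficient of $\hat B-\hat B(0)$, insert a smooth cutoff at $|k|\sim1/|j|$. The inner part is $O(|j|^{-1-\gamma})$. So is the outer part, after two integrations by parts.
\end{proof}

\begin{lemma}\label{lem:rec}
Let $k_m$ lie in a compact subset of $(0,\pi)$, with $\sum_m|k_{m+1}-k_m|\le1$. If $a_{m+1}+a_{m-1}-2a_m\cos k_m=r_m$ for $1\le m<j$, then $|a_j|\le C\big(|a_0|+|a_1|+\sum_{1\le m<j}|r_m|\big)$.
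\end{lemma}

\begin{proof}
We may assume that the sequences are real. The norms $|(a,a')|_k=(a^2+a'^2-2aa'\cos k)^{1/2}$ are uniformly equivalent and depend smoothly on $k$. The map $(a,a')\mapsto(2a\cos k-a',a)$ preserves $|\cdot|_k$. Hence $E_m=|(a_m,a_{m-1})|_{k_m}$ satisfies $E_{m+1}\le(1+C|k_{m+1}-k_m|)(E_m+|r_m|)$, and the result follows by iteration.
\end{proof}

\end{document}
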